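\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gp}{\gamma^{+}}
\newcommand{\gm}{\gamma^{-}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{openpb}{Open Problem}

\title{Rule 54 is Intrinsically Universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  A cellular automaton is intrinsically universal if every cellular
  automaton is a sub-automaton of one of its rescalings. We prove that
  elementary rule 54 has this property. The top class of injective
  bulking therefore contains an automaton with two states and radius
  one, which settles the question of the least number of states needed
  for intrinsic universality with nearest neighbors. The simulation is
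  one-to-one and needs no shift. It rests on a short list of particle
  collisions, whose space-time diagrams are printed in the paper.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Bulking compares cellular automata (CA) by embedding their space-time
diagrams into one another up to a change of scale. Two of the three
quasi-orders studied by Delorme, Mazoyer, Ollinger and
Theyssier~\cite{DMOT}, the injective and the mixed one, have a greatest
class. Its members are the \emph{intrinsically universal} CA. To
interpret this classification one needs to know how simple a member of
the top class can be. In particular, does the class contain one of the
256 elementary rules, or only automata designed for the purpose?

In dimension two, Banks reached the optimum of two states in
1970~\cite{Banks}. In dimension one with nearest neighbors, the number
of states was brought down by successive constructions, from Albert and
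\v{C}ulik~\cite{AC} to the six states of Ollinger~\cite{Oll02} and the
four states of Ollinger and Richard~\cite{OR}. Among elementary rules,
rule 110 is Turing-universal~\cite{Cook} and P-complete~\cite{NW}. These
properties do not imply intrinsic universality
\cite[section~5.2]{DMOT}, and the question for rule 110 is raised
in~\cite{Oll09}. The difference is substantial. A Turing computation may
consume its surroundings, whereas an intrinsic simulation runs
everywhere at once and must restore all its machinery at each step.

We show that \emph{rule 54 is intrinsically universal}.

The particles of this rule and their basic collisions were described by
Boccara, Nasser and Roger~\cite{BNR} and by Hanson and
Crutchfield~\cite{HC}, whose names we keep. Martin studied their
phases~\cite{Martin}, and Redeker determined all two-particle
collisions~\cite{Redeker}. Mart\'{\i}nez, Adamatzky and McIntosh
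catalogued many multiple collisions and found individual logic
gates~\cite{MAM06,MAM14}. Wolfram asked whether the rule is universal in
any sense \cite[p.~697]{NKS}. Like~\cite{Cook,OR}, our proof first
establishes some collisions and then reasons only on particles.

The construction sends a periodic train of particles through an infinite
row of stationary ones. The train is the program, and the distances
between stationary particles are the data. Each crossing produces an
echo. When an echo returns almost exactly as the next particle of the
train arrives, a distance changes by one unit. Such collisions also
delay the train, and delays that depend on the data would eventually
destroy it. The main work is to arrange that all particles of the train
are delayed at the same rate, whatever the data.

\paragraph{Overview of the paper} Section~\ref{sec:def} states the
result. Section~\ref{sec:part} gives the collisions and turns them into
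a calculus on integers. Section~\ref{sec:prog} uses this calculus to
build pieces of train that act on the data without being damaged.
Section~\ref{sec:reg} assembles them into a register machine that can
iterate any CA. Section~\ref{sec:top} deduces a simulation by rectangular
blocks.

\subsection{Definitions}
\label{sec:def}

A CA of radius $r$ with finite state set $Q$ is a map $G:Q^\ZZ\to Q^\ZZ$
of the form $G(c)_z=g(c_{z-r},\dots,c_{z+r})$. A \emph{diagram} of $G$
is a bi-infinite orbit, seen as a coloring of $\ZZ^2$ with space as the
first coordinate. Rule 54 is the CA $F$ on $\{0,1\}^\ZZ$ given by
\[F(c)_z=c_z\oplus(c_{z-1}\vee c_{z+1}).\]
For $\iota:Q\to\{0,1\}^m$, we denote by $\overline\iota$ the map that
replaces each letter of a configuration by its image.

\begin{thm}
  \label{thm:main}
  For every CA $G$ of radius $1$ with state set $Q$, there are integers
  $m,t\geq1$ and an injective map $\iota:Q\to\{0,1\}^m$ such that
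  \[F^{t}\circ\overline\iota=\overline\iota\circ G.\]
\end{thm}

In the notation of~\cite{DMOT} this reads $G\sqsubseteq F^{\langle
m,1,t,0\rangle}$. Packing cells brings any CA to radius $1$, so $F$ is a
maximum for $\preccurlyeq_i$ and for $\preccurlyeq_m$. By
\cite[theorem~5.1]{DMOT}, every such maximum is strongly universal: the
simulated CA need not be rescaled, whatever its radius.

\section{From Particles to Integers}
\label{sec:part}

This section contains everything we need about the local rule. Cells are
the unit intervals of the real line, so that an integer position is a
boundary between two cells.

\subsection{Collisions}

The \emph{ether} is the diagram with successive rows
$(1000)^\infty$, $(1101)^\infty$, $(0010)^\infty$, $(0111)^\infty$. Its
periods are generated by $(2,2)$ and $(-2,2)$. Three particles separate
translates of the ether. With the bar at position $x$ at time $t$, they
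are:
\[
\begin{array}{llll}
  \gp(u): & {}^\infty(0111)\,|\,(0001)^\infty, & u=t-x, & \text{period }(2,2),\\
  \gm(v): & {}^\infty(1000)\,|\,(1110)^\infty, & v=t+x, & \text{period }(-2,2),\\
  \alpha(a): & {}^\infty(0111)\,|\,(1110)^\infty, & a=x, & \text{period }(0,4).
\end{array}
\]
A particle is determined by its parameter and the ether on one side. We
write $\gm(v_1,v_2,\dots)$ for a group of parallel particles, and
similarly for $\gp$. The rule is symmetric, so every collision has a
mirror image.

\begin{lm}
  \label{lm:coll}
  Rule 54 has the following collisions.
  \[
  \begin{array}{clcl}
  (a)& \gp(8)\ \alpha(0) &\to& \gm(7,11)\ \alpha(1)\ \gp(9)\\
  (b)& \gp(8)\ \alpha(0)\ \gm(16,20) &\to& \gm(7,11,19,23)\ \alpha(3)\ \gp(17)\\
  (c)& \gp(8)\ \alpha(0)\ \gm(12,16) &\to& \gm(7,11,15,19)\ \alpha(3)\ \gp(13)\\
  (d)& \gp(8)\ \alpha(0)\ \gm(8,12) &\to& \gm(7,15)\ \alpha(1)\ \gp(13)\\
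  (e)& \gp(12)\ \alpha(0)\ \gm(8,12) &\to& \gm(11,19)\ \alpha(-1)\ \gp(21)\\
  (f)& \gp(16)\ \alpha(0)\ \gm(8,12) &\to& \gm(15,19)\ \alpha(-1)\ \gp(21)\\
  (g)& \gp(16)\ \alpha(0)\ \gm(8,12,20,24) &\to& \gm(15,19,23,27)\ \alpha(1)\ \gp(25)\\
  (h)& \gp(16)\ \alpha(0)\ \gm(8,16) &\to& \gm(15,23)\ \alpha(-1)\ \gp(25)\\
  (i)& \gp(16,20)\ \alpha(0)\ \gm(8,12) &\to& \alpha(-2)\\
  (j)& \alpha(0)\ \gm(8,12) &\to& \gm(9,17)\ \alpha(-2)\ \gp(17,21)\\
  (k)& \alpha(0)\ \gm(8,12,20,24) &\to& \gm(9,17)\ \alpha(-2)
  \end{array}
  \]
\end{lm}
\begin{proof}
  The diagrams are given in figures~\ref{fig:one} and~\ref{fig:two}.
  Outside the window shown there is only ether, together with the
  incoming and outgoing particles. Row 15 of $(f)$, $(g)$, $(h)$ is row
  5 of $(a)$, $(c)$, $(d)$ respectively, moved two cells to the left.
  Each of the remaining diagrams ends with $\alpha$ restored, and any
  particle still adjacent to it then leaves as in rows 13--17 of $(a)$.
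\end{proof}

\begin{figure}[p]
\footnotesize
\begin{verbatim}
 t  (a)                        (b)                        (c)
 5  101110111000|000100010001  101110111000|000100010001  101110111000|000100011101
 6  010001000100|001110111011  010001000100|001110111010  010001000100|001110100011
 7  111011101110|010001000100  111011101110|010001000111  111011101110|010001110100
 8  000100010001|111011101110  000100010001|111011101000  000100010001|111010001110
 9  101110111010|000100010001  101110111010|000100011101  101110111010|000111010001
10  010001000111|001110111011  010001000111|001110100011  010001000111|001000111011
11  111011101000|110001000100  111011101000|110001110100  111011101000|111101000100
12  000100011101|001011101110  000100011101|001010001110  000100011101|000011101110
13  101110100011|111100010001  101110100011|111111010001  101110100011|100100010001
14  010001110100|000010111011  010001110100|000000111011  010001110100|011110111011
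15  111010001110|000111000100  111010001110|000001000100  111010001110|100001000100
16  000111010001|001000101110  000111010001|000011101110  000111010001|110011101110
17  101000111011|111101110001  101000111011|100100010001  101000111010|001100010001
18                             011101000100|011110111011  011101000111|010010111011
19                             100011101110|100001000100  100011101000|111111000100
20                             110100010001|110011101110
21                             001110111010|001100010001
22                             010001000111|010010111011
23                             111011101000|111111000100

 t  (d)                        (e)                        (f)
 5  101110111000|000111010001  101110001000|000111010001  100010001000|000111010001
 6  010001000100|001000111011  010001011100|001000111011  010111011100|001000111011
 7  111011101110|011101000100  111011100010|011101000100  111000100010|011101000100
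 8  000100010001|100011101110  000100010111|100011101110  000101110111|100011101110
 9  101110111010|010100010001  101110111000|010100010001  101110001000|010100010001
10  010001000111|111110111011  010001000100|111110111011  010001011100|111110111011
11  111011101000|000001000100  111011101111|000001000100  111011100011|000001000100
12  000100011100|000011101110  000100010000|100011101110  000100010100|100011101110
13  101110100010|000100010001  101110111001|110100010001  101110111111|110100010001
14  010001110111|001110111011  010001000110|001110111011  010001000000|001110111011
15  111010001000|110001000100  111011101001|010001000100  111011100000|010001000100
16  000111011101|001011101110  000100011111|111011101110
17  101000100011|111100010001  101110100000|000100010001
18                             010001110000|001110111011
19                             111010001000|010001000100
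20                             000111011100|111011101110
21                             101000100011|000100010001
22                             011101110100|101110111011
23                             100010001111|110001000100
\end{verbatim}
\caption{Collisions $(a)$--$(f)$. The bar is position $0$ and time
  increases downwards.}
\label{fig:one}
\end{figure}

\begin{figure}[p]
\footnotesize
\begin{verbatim}
 t  (g)                        (h)                        (i)
 5  100010001000|000111010001  100010001000|000111011101  100010001000|000111010001
 6  010111011100|001000111011  010111011100|001000100011  010111011100|001000111011
 7  111000100010|011101000100  111000100010|011101110100  111000100010|011101000100
 8  000101110111|100011101110  000101110111|100010001110  000101110111|100011101110
 9  101110001000|010100010001  101110001000|010111010001  101110001000|010100010001
10  010001011100|111110111010  010001011100|111000111011  110001011100|111110111011
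11  111011100011|000001000111  111011100011|000101000100  001011100011|000001000100
12  000100010100|100011101000  000100010100|101111101110  011100010100|100011101110
13  101110111111|110100011101  101110111111|110000010001  100010111111|110100010001
14  010001000000|001110100011  010001000000|001000111011  110111000000|001110111011
15  111011100000|010001110100  111011100000|011101000100  001000100000|010001000100

 t  (j)                        (k)
 5  100010001000|000111010001  100010001000|000111010001
 6  110111011100|001000111011  110111011100|001000111011
 7  001000100010|011101000100  001000100010|011101000100
 8  011101110111|100011101110  011101110111|100011101110
 9  100010001000|010100010001  100010001000|010100010001
10  110111011100|111110111011  110111011100|111110111010
11  001000100011|000001000100  001000100011|000001000111
12  011101110100|100011101110  011101110100|100011101000
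13  100010001111|110100010001  100010001111|110100011101
14  110111010000|001110111011  110111010000|001110100011
15  001000111000|010001000100  001000111000|010001110100
16  011101000100|111011101110  011101000100|111010001110
17  100011101111|000100010001  100011101111|000111010001
18  110100010000|101110111011  110100010000|101000111011
19  001110111001|110001000100  001110111001|111101000100
20  010001000110|001011101110  010001000110|000011101110
21  111011101001|011100010001  111011101001|000100010001
22  000100011111|100010111011  000100011111|101110111011

    absorption, d=4            absorption, d=8
 0  111000 1 00011101          111000 1 00011101
 1  000101 1 10100011          000101 1 10100010
 2  101110 0 01110100          101110 0 01110111
 3  010001 0 10001110          010001 0 10001000
 4  111011 1 11010001          111011 1 11011101
 5  000100 0 00111011          000100 0 00100011
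 6  101110 0 01000100          101110 0 01110100
\end{verbatim}
\caption{Collisions $(g)$--$(k)$ and the two absorptions, whose central
  column is set apart.}
\label{fig:two}
\end{figure}

The next lemma provides the remaining collisions, two of which come in
infinite families.

\begin{lm}
  \label{lm:abs}
  \par\noindent
  \begin{enumerate}
  \item For $d\in\{4,8\}$ we have the \emph{absorption}
    $\gp(u)\ \gm(v,v+d)\to\gp(u+d)$. The groups $\gm(v,v+4,v+8,v+12)$
    and $\gm(v,v+4,v+12,v+16)$ are absorbed as two successive pairs.
  \item If one of these groups, with $v\geq20$, is added to the right of
    $(a)$, the outcome is that of $(a)$ followed by the absorption.
  \item If $\gp(u)$, with $u\geq20$, is added to the left of $(k)$, the
    outcome is $\gm(u+3,u+7)\ \alpha(-1)\ \gp(u+9)$.
  \end{enumerate}
\end{lm}
\begin{proof}
  The periods of $\gp$ and $\gm$ generate those of the ether, so these
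  particles meet in only one way (this is the counting argument
  of~\cite{HSC}). The absorptions are shown in figure~\ref{fig:two},
  with the central column centered at $(v-u)/2$. Row 6 for $d=8$ is row
  2 for $d=4$. A further pair meets the outgoing $\gp$ in the same way:
  if it starts at $v+8$, then row 6 is a translate of row 0. This proves
  assertion 1.

  To the left of the central column, an absorption agrees with the
  diagram of the undisturbed $\gp(u)$. To the right, it agrees with the
  undisturbed pair until the $\gp$ leaves. Moreover, since the radius is
  $1$, two diagrams that agree on two adjacent columns can be glued
  along them.

  In assertion 2, the central column lies to the right of position $5$,
  and $(a)$ agrees with an undisturbed $\gp(9)$ to the right of position
  $2$. So the two diagrams can be glued. In assertion 3, the central
  column lies to the left of position $-5$, and $(k)$ agrees with an
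  undisturbed $\gm(9,17)$ to the left of position $-3$. Gluing gives
  $\gp(u+8)$ and $\alpha(-2)$. These reach row 5 of a translate of $(a)$
  at time $u+3\geq23$, after the end of $(k)$.
\end{proof}

Since the left side of an absorption is undisturbed, we also have
$\gp(u,u+8)\ \gm(v,v+4)\to\gp(u+4,u+8)$: the second $\gp$ has not yet
reached the central column in row 6.

\subsection{Rays, Walls and Packets}

The $\alpha$ particles will be called \emph{walls} and are numbered by
$j\in\ZZ$ from left to right. Two consecutive walls enclose a
\emph{cavity}. The walls are crossed by $\gp$ particles called
\emph{rays}, numbered by $i\in\ZZ$ in order of passage. At each crossing
a ray sends back a group of $\gm$ particles, called a \emph{packet}.
Relative to its first parameter, a packet has one of the shapes
\[N=(0,4),\quad P_1=(0,4,12,16),\quad P_2=(0,4,8,12),\quad P_3=(0,8).\]
The last three are called \emph{heavy}.

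When ray $i$ arrives at wall $j$, we write the parameters of the ray, of
the wall and of the first particle sent back as
\begin{equation}
  \label{eq:coord}
  u=4U+5j,\qquad a=2X+5j+i,\qquad v=4W+15j+2i-1.
\end{equation}
The integers $U$ and $W$ are the \emph{dates} of the ray and of the
packet, and the integer $X$ is the \emph{place} of the wall. All delays,
displacements and lengths are measured in these units until
section~\ref{sec:top}.

Let $W'$ be the date of the packet sent by ray $i-1$ from wall $j+1$,
and put
\[k=U+X-W'.\]
The first parameter of that packet is $u+2a+12-4k$. Hence $k$ selects
the collision, and lemmas~\ref{lm:coll} and~\ref{lm:abs} translate into
table~\ref{tab:rules}. There, $\Delta U$ is the change of date between
the arrivals at walls $j$ and $j+1$, and $\Delta X$ is the displacement
of wall $j$. The packet sent back has date $U+X$, except in the last
line, where it has date $U+X+1$.

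\begin{table}[ht]
\[
\begin{array}{cc|rrc|l}
  k & \text{packet met} & \Delta U & \Delta X & \text{packet sent} & \text{collision}\\
  \hline
  & \text{none} & -1 & 0 & N & (a)\\
  \leq0 & N & 0 & 0 & N & \text{lemma~\ref{lm:abs}(2)}\\
  \leq0 & \text{heavy} & 1 & 0 & N & \text{lemma~\ref{lm:abs}(2)}\\
  \hline
  1 & N & 1 & 1 & P_1 & (b)\\
  2 & N & 0 & 1 & P_2 & (c)\\
  3 & N & 0 & 0 & P_3 & (d)\\
  4 & N & 1 & -1 & P_3 & (e)\\
  5 & N & 0 & -1 & N & (f)\\
  \hline
  5 & P_1 & 1 & 0 & P_2 & (g)\\
  5 & P_3 & 1 & -1 & P_3 & (h)\\
  \geq6 & P_1 & 1 & -1 & N & \text{lemma~\ref{lm:abs}(3)}
\end{array}
\]
\caption{A ray crosses a wall and the cavity to its right.}
\label{tab:rules}
\end{table}

For a ray entering a cavity, its \emph{gap} $g$ is its date at the left
wall minus the date of the previous ray at the right wall. The
\emph{length} $D$ of the cavity is the place of the right wall when the
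previous ray reached it, minus the current place of the left wall. Then
\[k=g-D.\]
The packet sent in the last line of the table lowers this by $1$, but it
will only be met with very negative $k$.

We also need a short-lived pair $\gp(u,u+4)$ between two rays, called a
\emph{token}. Its date and gap are those of its first particle. It
receives no number $i$. Tokens obey three rules.
\begin{description}
\item[Passage.] A token of date $U$ arriving with very negative $k$
  undergoes the mirror image of $(j)$ and then absorbs a packet $N$. It
  keeps its date, moves the wall from $X$ to $X+1$, and sends back a
  packet $N$ of date $U+X+3$.
\item[Cut.] If $g-D$ is large, a packet $N$ reaches the left wall long
  before the ray and undergoes $(j)$. The wall moves by $-1$, a token
  with gap $D+4$ is created, and the ray is delayed by $2$ in the
  preceding cavity by absorbing the transmitted pair. After the passage
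  of the token through the right wall, the length is $D+2$. The ray then
  meets the packet of the token, with
  \begin{equation}
    \label{eq:cut}
    k=(g+2)-(D+4)-(D+1)-3=g-2D-6 .
  \end{equation}
\item[Capture.] A token arriving with $k=5$ vanishes together with the
  packet $N$, by $(i)$, and the length increases by $1$. With $k=1$ the
  mirror image occurs and the length decreases by $1$. The next ray
  finds no packet in this cavity or in the preceding one, so its date
  decreases by $2$.
\end{description}

A \emph{schedule} is an assignment of dates and places that obeys these
rules and table~\ref{tab:rules}. It is \emph{sparse} if its collisions
are further apart than a suitable absolute constant, except for those
treated together in lemma~\ref{lm:abs}.

\begin{lm}
  \label{lm:real}
  Every sparse schedule describes a diagram of $F$, in which each cell
  is determined by the nearby collisions.
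\end{lm}
\begin{proof}
  The parameters of the particles match by construction, so it remains
  to match the ethers. Let $E$ be the ether just to the left of
  $\alpha(0)$ at the start of the collisions of lemma~\ref{lm:coll}. For
  ray $i$ at wall $j$, the corresponding ether is $E$ translated by
  $(a,u+a)$. By~\eqref{eq:coord}, this vector is congruent to
  $(i+j,i+2j)$ modulo the periods of $E$. The same holds for a passage,
  cut or capture at wall $j$ between rays $i-1$ and $i$.

  Row 5 of $(a)$ shows that the ether behind a ray is translated by
  $(1,1)$, and the ether to the right of a wall by $(1,2)$. Two parallel
  $\gp$ or $\gm$ particles have the same ether on both sides. All
  collisions at walls are therefore compatible with filling the region
  between rays $i-1,i$ and walls $j-1,j$ by $E+(i+j,i+2j)$, outside
  packets and tokens. Absorptions impose no further condition.
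\end{proof}

\section{Trains That Restore Themselves}
\label{sec:prog}

We group the cavities into \emph{units}. Unit $n$ consists, from left to
right, of a \emph{motor} $M_n$ and two cavities $Y_n$ and $Z_n$. We use
the same letters for their lengths. The wall between $M_n$ and $Y_n$ is
the \emph{link}, and the wall between $Y_n$ and $Z_n$ is the
\emph{register wall}. Units of one parity, and their motors, are said to
be of type $\mA$. The others are of type $\mB$.

Let $L$ be a large even integer. Motors have length $L+O(1)$ and the
other cavities have length $2L+O(1)$. A ray or token whose gap is at
most $L+O(1)$ thus crosses every $Y_n$ and $Z_n$ with very negative $k$,
and we will not mention these crossings.

\emph{Every ray will be delayed by $1$ for every two units it crosses.}
It is then enough to give its gap at one type of motor. The gap at the
other type follows by adding its delays and subtracting those of the
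previous ray. A ray is said to be \emph{delayed at} a motor if it has
$k\in\{1,4\}$ there, or if it absorbs a heavy packet sent from the left
wall of that motor. In the second case, the delay precedes its arrival
and is included in its gap.

A \emph{short ray} has gap $\lambda$, up to $1$, where $\lambda$ is a
large absolute constant. It always follows a ray that sends a heavy
packet from exactly one type of motor. It is delayed there and changes
nothing else. After a short ray delayed at type $S$, we say that the
\emph{state} is $(a,b,S)$ if all $\mA$ motors have length $a$ and all
$\mB$ motors have length $b$. We abbreviate
\[[b]=(b-1,b,\mB).\]
The motor lengths in a state, and the dates of the short ray, never
depend on the data.

All schedules below are sparse when $\lambda$ and $L$ are large. Indeed,
cuts occur with $L/2-O(1)\leq g-D\leq L+O(1)$, far from any ray, and the
transmitted pair is absorbed well inside the preceding cavity. The last
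line of table~\ref{tab:rules} is only used with $k=O(1)$.

\subsection{Driving the Motors}

\begin{lm}
  \label{lm:motor}
  The following changes of state can be made without moving any link or
  register wall:
  \begin{enumerate}
  \item $(a,b,S)\to(a-1,b,\mA)$, if $b\geq a+2$ or if the state is $[b]$;
  \item $(a,b,\mA)\to(a+1,b,\mA)$, if $b\geq a+5$;
  \item $(b-4,b,\mA)\to[b-1]$.
  \end{enumerate}
  In particular, $[b-1]$ can be reached from $[b]$ and from any
  $(a,b,\mA)$ with $b\geq a+2$.
\end{lm}
\begin{proof}
  Each of the following sequences is completed by a short ray.
  \begin{enumerate}
  \item Send a ray with gap $a+1$ at $\mA$, where $k=1$. Its gap at
    $\mB$ is $a+2$ if $S=\mA$ and $a+1$ if $S=\mB$. So $k\leq0$ there.
  \item Send a ray with gap $a+4$ at $\mA$, where $k=4$. Its gap at
    $\mB$ is $a+5\leq b$.
  \item Send a ray with gap $b+1$ at both motors. It has $k=5$ at $\mA$
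    and $k=1$ at $\mB$, and leaves lengths $b-3$ and $b-1$. The next ray
    is delayed at $\mB$ by the heavy packet. Give it gap $b+2$ at both
    motors. It has $k=5$ at $\mA$ and $k=3$ at $\mB$, and leaves lengths
    $b-2$ and $b-1$.\qedhere
  \end{enumerate}
\end{proof}

\subsection{Moving the Links}

A ray needs a gap close to $2L$ to act on $Y_n$ or $Z_n$. Such a gap
causes a cut at one motor, and the token is captured at the next. The
full gap is thus present in every second unit. In the next lemma, the
first ray is delayed at a link or not, according to the data, and the
following motor makes up the difference.

\begin{lm}[Probes]
  \label{lm:probe}
  Let the state be $[b]$ and let $T\in\{2b+10,2b+11\}$. Suppose that
  $Z_n>T$ in all $\mA$ units.
  \begin{description}
  \item[Push.] If all $\mA$ units have $Y_n\geq T-1$, there is a
    sequence of rays that moves by $+1$ the links of those with
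    $Y_n=T-1$.
  \item[Pull.] If all $\mA$ units have $Y_n=T-4$ or $Y_n\geq T$, there
    is a sequence of rays that moves by $-1$ the links of those with
    $Y_n=T-4$.
  \end{description}
  Both sequences end in state $[b+2]$. They also move the link and the
  register wall of every $\mB$ unit by $+1$. No other link or register
  wall moves.
\end{lm}
\begin{proof}
  If $T=2b+10$, first go to $(b-2,b,\mA)$. The state is now $(a,b,S)$
  with $T=a+b+12$ and $a\leq b-1$. Put $\eta=1$ in an $\mA$ unit whose
  link is to be moved, and $\eta=0$ in the other $\mA$ units.

  \emph{Ray 1} has gap $T$ in the cavities $Y_n$ of type $\mA$. If
  $\eta=0$, it has $k\leq0$ there. If $\eta=1$, it has $k=1$ in a push
  and $k=4$ in a pull. In that case the link moves as required, the ray
  is delayed by $1$, and it sends $P_1$ or $P_3$, respectively, into the
  motor. It crosses $Z_n$ with $k\leq0$.

  Its gap at $\mB$ is $2b+10+\eta$. A cut occurs, followed by $k=4+\eta$
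  according to~\eqref{eq:cut}. This last collision delays the ray by
  $1-\eta$, and leaves $\mB$ with length $b+3$ in both cases. The token
  starts with gap $b+4$, passes the link and the register wall of the
  $\mB$ unit, and reaches $\mA$ with gap $a+5$. It is captured, and
  $\mA$ takes length $a+1$. The total delay of ray 1 is
  \[\eta+2+(1-\eta)-2=1.\]

  \emph{Ray 2} has gap $a+6$ at $\mA$, so $k=5$. By $(f)$, $(g)$ or
  $(h)$ it is delayed by $\eta$, and it sends a heavy packet exactly
  when $\eta=1$. The displacement of the link now counts in the length
  of $\mA$, which becomes $a+2$ in a push and $a+2-\eta$ in a pull.
  Before $\mB$, the packet of ray 1 delays ray 2 by $1-\eta$. Its gap at
  $\mB$ is $a+6+1-3\leq b+3$, so $k\leq0$.

  \emph{Ray 3} is timed to have gap $a+3$ at $\mA$. If $\eta=1$, it
  absorbs a heavy packet before arriving. Ray 2 was then delayed as
  well, so the gap is unchanged.
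  \begin{itemize}
  \item In a pull, $k=1+\eta$. The total delay is $\eta+(1-\eta)=1$, and
    $\mA$ takes length $a+1-\eta$.
  \item In a push, $k=1$ and the ray leaves the motor late by $\eta$. A
    ray that is late by $1$ has $k=2$ instead of $k=1$ at the next $\mA$
    motor, which cancels this lateness. Thus the lateness after each
    $\mA$ motor is exactly the value of $\eta$ in that unit. For either
    value of $k$, $\mA$ takes length $a+1$.
  \end{itemize}
  In all cases, ray 3 sends a heavy packet from $\mA$, and its gap at
  $\mB$ is at most $a+4\leq b+3$.

  A push ends with a short ray, in state $(a+1,b+3,\mA)$. In a pull, we
  first send a ray with gap $a+3$ at both motors. It is delayed at $\mA$
  by the heavy packet and has $k=2+\eta$ there, which brings $\mA$ to
  length $a$ for both values of $\eta$. A short ray then gives the state
  $(a,b+3,\mA)$. We conclude by lemma~\ref{lm:motor}.
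\end{proof}

A push in which all $\mA$ units have $Y_n\geq T$ is called an \emph{idle
probe}. It serves to increase $b$ and to move one type of unit relative
to the other.

\subsection{Moving the Register Walls}

Probes do not destroy information. For this we use $(g)$ and the last
line of table~\ref{tab:rules}, which send two neighboring places to the
same one.

\begin{lm}[Erasers]
  \label{lm:erase}
  Let the state be $(b-2,b,\mA)$ and let $3L/2\leq T\leq2b$. Suppose
  that $Y_n\geq T$ in all $\mB$ units, and that these units either all
  have $Z_n\geq T$ or all have $Z_n\leq T-5$. There is a sequence of
  rays that moves by $-1$ the register walls of the $\mB$ units with
  $Z_n\leq T-6$. It also moves the link and the register wall of every
  $\mA$ unit by $+1$. No other link or register wall moves. The final
  state is $(b,b-1,\mA)$, that is, $[b]$ with the two types exchanged.
\end{lm}
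\begin{proof}
  Put $\eta=1$ in a $\mB$ unit with $Z_n=T-5$, and $\eta=0$ in the other
  $\mB$ units.

  \emph{Ray 1} has gap $b-1$ at $\mA$, so $k=1$. It leaves $\mA$ with
  length $b-3$ and sends $P_1$ into the cavity $Z_n$ on its left. Its
  gap at $\mB$ is $b$, so $k=0$ there.

  \emph{Ray 2} has gap $T$ in the cavities $Y_n$ and $Z_n$ of type
  $\mB$. It crosses $Y_n$ with $k\leq0$ and meets $P_1$ with $k=T-Z_n$.
  In each of the cases $k\leq0$, $k=5$ and $k\geq6$, it is delayed by
  $1$ and the register wall moves as claimed. It sends a heavy packet
  from this wall exactly when $\eta=1$.

  Its gap at $\mA$ is again $T$. A cut brings $\mA$ to length $b-1$, and
  is followed by $k=T-2b\leq0$. The token has gap $b+1$, passes the link
  and the register wall of the $\mA$ unit, and is captured at $\mB$ with
  $k=1$. So $\mB$ takes length $b-1$. The total delay of ray 2 is
  $1+2-2=1$.

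  \emph{Ray 3} is timed to have gap $b$ at $\mB$, so $k=1$. In the
  following cavity $Y_n$ it becomes late by $\eta$. Its gap at $\mA$ is
  $b+1+\eta-3\leq b-1$, so $k\leq0$. As in a push, the lateness is
  cancelled at the next $\mB$ motor, where $k=1+\eta$. In both cases
  $\mB$ takes length $b-2$ and a heavy packet is sent.

  A short ray now gives the state $(b-1,b-2,\mB)$. Finally, send a ray
  with gap $b+3$ at both motors, followed by a short ray. The first of
  these has $k=4$ at $\mA$ and $k=5$ at $\mB$, so we reach
  $(b,b-1,\mA)$.
\end{proof}

By lemma~\ref{lm:motor}, an eraser can be applied from state $[b]$. An
eraser with $T=3L/2$ is called \emph{idle}. It serves to exchange the
two types.

\section{A Register Machine}
\label{sec:reg}

We now hide the rays behind a small instruction set. Fix a constant $C$.
The row of walls is \emph{at rest} if the state is $[L-4C]$, the even
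units are of type $\mA$, and consecutive links are $5L-C$ apart. It is
then described, up to translation, by the \emph{registers}
\[y_n=Y_n-2L.\]
At each point of a program, the registers will take their values in a
finite set known in advance.

\subsection{Instructions}

An instruction acts on all registers of a chosen parity, its
\emph{targets}. The other registers are its \emph{sources}.
\begin{description}
\item[$\mathrm{Add}(c)$] adds $c$ to the targets. It is allowed when
  they all have the same known value.
\item[$\mathrm{Max}(\theta,c,c')$] replaces each target $y_n$ by
  $\max(y_n,c)$ if $y_{n+1}=\theta$, and by $\max(y_n,c')$ otherwise. It
  then subtracts from all targets a known constant, independent of the
  data. It is allowed when $c=c'$, or when every source is either equal
  to $\theta$ or at least $\theta+3+\max(0,c'-c)$.
\end{description}

\begin{lm}
  \label{lm:instr}
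  Consider a finite list of allowed instructions. If $C$ is large
  enough, and then $L$ is large enough, the list is executed by a
  sequence of rays that begins and ends at rest. The numbers of rays and
  of tokens used do not depend on $L$ or on the data.
\end{lm}
\begin{proof}
  We treat one instruction. Here $O(1)$ is independent of $C$ and $L$.
  At rest, $Z_n=2L+3C+O(1)$. After an idle eraser if necessary, the
  sources of Max, or the targets of Add, are of type $\mA$.

  To apply a probe with gap $T$, we need the state $[b]$ with
  $T\in\{2b+10,2b+11\}$. We reach it by lowering $b$ in steps of $1$
  (lemma~\ref{lm:motor}) and raising it in steps of $2$ by idle probes.
  These can be taken with gap at most $T-4$, so they are indeed idle. We
  begin by raising $b$ in this way to $L+O(1)$, which takes $2C+O(1)$
  idle probes. We then have
  \[Z_n=2L+C+O(1)\ \text{ in $\mA$ units},\qquad
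    Z_n=2L-3C+O(1)\ \text{ in $\mB$ units}.\]
  For large $C$, the condition $Z_n>T$ of lemma~\ref{lm:probe} holds
  throughout. The conditions $T\leq2b$ and $T\leq Y_n$ of
  lemma~\ref{lm:erase} now hold for $T=2L-3C+O(1)$. Another $O(1)$
  probes and erasers do not affect these estimates.

  Add is a succession of pushes or pulls. For Max, put $s=c-c'$. Move by
  $s$ the links of the sources equal to $\theta$, using pushes if $s>0$
  and pulls if $s<0$. The condition on the sources is exactly what is
  needed for this move and for the opposite move later. For a target $n$
  we now have $Z_n=\text{constant}-w_n$, where
  \[w_n=\begin{cases} y_n-s&\text{if the source $y_{n+1}$ was $\theta$,}\\
    y_n&\text{otherwise.}\end{cases}\]
  Let $w$ be a known lower bound for the $w_n$. Apply the eraser for
  which $w_n=w$ corresponds to $Z_n=T-5$, followed by an idle eraser.
  This replaces $w_n$ by $\max(w_n,w+1)-1$. Repeating it replaces $w_n$
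  by $\max(w_n,c')$, minus a known constant. Moving the links back then
  gives the effect of Max.

  To return to rest, lower $b$ to $L-4C$ and exchange the types. The
  links of the new $\mB$ units are behind by $2C+O(1)$. An idle probe
  followed by two lowerings of $b$ advances them by $1$. Repeat this as
  often as needed, taking into account a last idle eraser if one is
  needed to restore the types.
\end{proof}

\subsection{Iterating a Cellular Automaton}

Let $\sigma$ be the shift, $\sigma(c)_z=c_{z+1}$.

\begin{lm}
  \label{lm:iter}
  Let $H$ be a CA of radius $1$. There is an injective coding of its
  states by integers, a list of allowed instructions, and an integer
  $q\geq1$ with the following property. If the registers $y_{4z}$ encode
  a configuration $c$ and the others have fixed blank values, then after
  the list they encode $\sigma^qH(c)$ in the same way.
\end{lm}
\begin{proof}
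  We first work up to a known additive constant for each parity. The
  even registers hold a sequence of letters, with codes at least $3$
  apart. The odd registers are all equal. Max with $c=c'$ will be called
  \emph{raising} to $c$.

  \emph{Copying.} Let the sources take values
  $\theta_1<\dots<\theta_r$, at least $3$ apart, and let the targets be
  $0$. Let $\varphi_1\geq\dots\geq\varphi_{r-1}\geq0$ and
  $\varphi_r\geq0$. For $i=1,\dots,r-1$, apply
  $\mathrm{Max}(\theta_i,\varphi_i,c'_i)$ and then raise the sources to
  $\theta_{i+1}$. Here $c'_i=0$, except that $c'_{r-1}=\varphi_r$. This
  is allowed if $\varphi_r\leq\varphi_{r-1}$, or if
  $\theta_r-\theta_{r-1}\geq3+\varphi_r$. At the end, a target whose
  source was $\theta_i$ holds $\varphi_i$, and the sources are all
  equal.

  \emph{Recoding.} Copy once, reversing the order of the codes and
  putting the formerly lowest letter far above all others. A second copy
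  restores the order of the other letters and puts this letter wherever
  we wish. Such moves generate all permutations. We can therefore give
  the letters any codes at least $3$ apart, at the price of shifting the
  sequence to the left.

  \emph{Rewriting.} Let $e,f,e'$ be distinct letters, and suppose that
  $ff$ does not occur. We show how to replace every factor $ef$ by
  $e'f$. Recode so that the three lowest codes are
  $\theta_f<\theta_e<\theta_{e'}$, and take $R\geq3+\theta_{e'}-\theta_f$.
  Apply $\mathrm{Max}(\theta_f,R,0)$ to the odd registers, which we may
  assume to be $0$. Then apply $\mathrm{Max}(0,\theta_f,\theta_{e'})$ to
  the even registers, and raise the odd registers to $R$. A letter
  changes only if it precedes an $f$ and its code is below
  $\theta_{e'}$. Such a letter is an $e$, and it becomes $e'$.

  \emph{Local maps.} Store $c$ as the sequence $\cdots
  c_0\,\square\,c_1\,\square\cdots$. Let $h$ be a function of two
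  letters. Using new letters $\hat y$ and $z'$, apply in turn all the
  rewritings of the forms
  \[\square\,y\to\hat y\,y,\qquad x\,\hat y\to h(x,y)'\,\hat y,\qquad
    \hat y\,z'\to\square\,z',\qquad z'\,\square\to z\,\square .\]
  Adjacent letters always belong to disjoint alphabets, so they are
  never equal. The result is that $c_z$ is replaced by $h(c_z,c_{z+1})$.
  The map $\sigma H$ is a composition of two such maps.

  Finally, recode to restore the initial codes. One more pair of copies,
  if necessary, makes the total shift a multiple of four registers. For
  each parity there is a moment when its registers are all equal. An Add
  inserted at that moment cancels the accumulated additive constant.
\end{proof}

\section{Reaching the Top}
\label{sec:top}

Two discrepancies separate lemma~\ref{lm:iter} from a simulation by
blocks. The data drift in space, and each step of $H$ is carried out
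along a ray rather than along a row. The next lemma removes the first.

\begin{lm}
  \label{lm:embed}
  Let $H$ be a CA of radius $1$. There are positive integers
  $\Lambda,t_1,t_2$ with $t_2\geq180\,t_1$, and a continuous map $\Phi$
  from diagrams of $H$ to diagrams of $F$, such that:
  \begin{enumerate}
  \item $\Phi$ turns the translations by $(1,0)$ and $(0,18)$ into the
    translations by $(\Lambda,t_1)$ and $(0,t_2)$;
  \item $\xi(0,0)$ is determined by a fixed finite window of $\Phi(\xi)$.
  \end{enumerate}
\end{lm}
\begin{proof}
  Call \emph{run} the sequence of rays given by lemmas~\ref{lm:instr}
  and~\ref{lm:iter}. A cell of $H$ occupies four units, hence twelve
  walls, over which every ray is delayed by $2$. By~\eqref{eq:coord},
  passing to the next cell of $H$ is the translation by
  \[\Lambda=8(5L-C)+60,\qquad t_1=\Lambda+68.\]

  In the cells of $F$, a ray advances each wall by $1$, in addition to
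  twice its change of place. A run therefore advances all links by a
  number $d$ of cells that does not depend on $L$. Two consecutive idle
  erasers lead from rest to rest. They use $16$ rays, including the
  preliminary moves, and increase every place by $1$. So they advance
  all links by $18$ cells.

  Take $L$ so large that $q\Lambda>d$. Let a \emph{period} consist of
  $18$ runs followed by $q\Lambda-d$ pairs of idle erasers. During a
  period, the links advance by $18q\Lambda$ cells and the data move back
  along the row by $18q$ cells of $H$. These two displacements cancel.
  The duration $t_2$ of a period grows quadratically with $L$, while
  $t_1$ grows linearly. We may thus assume $t_2\geq180\,t_1$.

  Given a diagram $\xi$ of $H$, repeat the period in both directions,
  with the registers following the rows of $\xi$. This is a sparse
  schedule, and we let $\Phi(\xi)$ be its diagram (lemma~\ref{lm:real}).
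  Each date and place differs from a fixed periodic pattern by a bounded
  amount, which depends on finitely many states of $\xi$. Hence $\Phi$
  is continuous and satisfies assertion 1. At the start of a period the
  links are at known positions, and the register walls display the
  current row of $\xi$. This gives assertion 2.
\end{proof}

To remove the second discrepancy we use the classical device of local
synchronization. We choose an automaton $H$ that can simulate $G$ along
rows of any small slope.

\begin{proof}[Proof of theorem~\ref{thm:main}]
  Let $g$ be the local rule of $G$. The automaton $H$ has stationary
  \emph{sites}, and \emph{messages} that move at speed $\pm1$ and cross
  each other freely. A message carries a letter of $Q$. A site carries a
  letter and a buffer, which is empty or holds a letter. A message
  reaching a site from the right is stored in the buffer. When a message
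  $x$ reaches, from the left, a site with letter $y$ and buffer $z$, the
  site \emph{fires}: it takes the letter $g(x,y,z)$, empties its buffer,
  and sends the new letter in both directions. Other transitions are
  arbitrary.

  Apply lemma~\ref{lm:embed} to $H$. The point $(z,s)$ of a diagram of
  $H$ corresponds to position $z\Lambda$ and time
  \[\tau(z,s)=z\,t_1+s\,t_2/18.\]
  By compactness and assertion 1 of the lemma, $\Phi$ is given by a
  local rule of bounded range around corresponding points. Choose large
  multiples $K$ and $\delta$ of $18$ with
  $\delta/K=18\,t_1/t_2\leq1/10$, and put
  \[m=K\Lambda,\qquad t=(K+\delta)\,t_2/18.\]
  The translations by $(K,-\delta)$ and $(0,K+\delta)$ then correspond
  to $(m,0)$ and $(0,t)$.

  For $c\in Q^\ZZ$, place site $i$ at position $iK$, and let it fire the
  letter $G^n(c)_i$ at time $n(K+\delta)-i\delta$ for each $n\geq0$.
  These firings lie on the lines $\tau=nt$. For $n\geq1$, the message
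  from the left neighbor arrives exactly at the firing time, and the
  message from the right neighbor arrives $2\delta$ steps earlier. We
  obtain a coloring $\xi_c$ of the half-plane $\tau>0$ that obeys the
  rule of $H$.

  For large $K$, a window of bounded size in this half-plane meets at
  most one site or one crossing of messages. It therefore also occurs in
  a diagram of $H$, with at most one site and with messages coming from
  infinity. Consequently the local rule of $\Phi$ applies to $\xi_c$,
  and produces an orbit of $F$ from time $t_0=\lfloor t/4\rfloor$ on.

  On the line $\tau=t_0$, the two messages fired by site $i$ are within
  $K/3$ of it. They and the site carry $c_i$, and the buffer is empty.
  For large $K$, the $m$ cells of row $t_0$ centered at position $im$
  thus form a word $\iota(c_i)$ that depends on $c_i$ alone. In the same
  way, row $t_0+t$ consists of the words $\iota(G(c)_i)$, at the same
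  positions. Hence $F^t\circ\overline\iota=\overline\iota\circ G$.

  Finally, suppose that $\iota(x)=\iota(y)$. The orbits obtained from
  the uniform configurations $x$ and $y$ then agree from time $t_0$ on.
  By assertion 2 of the lemma, they determine the letter of site $0$ at
  a point with $\tau$ close to $t/2$. This letter is $x$ in one case and
  $y$ in the other, so $x=y$.
\end{proof}

\section{Summary of results}

Rule 54 belongs to the top class of both $\preccurlyeq_i$ and
$\preccurlyeq_m$, and so does rule 147, which is obtained from it by
exchanging the two states. An automaton with one state simulates only
itself, which gives the following.

\begin{cor}
  The least number of states of an intrinsically universal
  one-dimensional CA of radius $1$ is two.
\end{cor}

The proof depends on the exact displacements in lemma~\ref{lm:coll}, and
it says nothing about the other elementary rules. In particular, the
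question of~\cite{Oll09} about rule 110 is not answered here.

\begin{openpb}
  Which elementary rules other than 54 and 147 are intrinsically
  universal?
\end{openpb}

\end{document}
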